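\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ha}{\mathbb H}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Gtwo}{\mathsf G_2'}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\diag}{\mathsf{diag}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Cr}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
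\numberwithin{equation}{section}

\title{Sambarino's Question in Infinitely Many Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sambarino asked whether every Borel Anosov subgroup of $\SL(d,\R)$ is virtually free or virtually a surface group. We show that the answer is negative in infinitely many dimensions. For every $d=2^k-1$ with $k\geq3$, the free product of a closed surface group with $\Z$ embeds as a Borel Anosov subgroup of $\SL(d,\R)$. The proof rests on a doubling procedure. It takes an orthogonal Borel Anosov representation $B$ with a second order positivity property, and deforms $B\oplus B\oplus\R$ to a Borel Anosov representation with the same property. The new spectral gaps are detected by parallel quadrics, which resemble those in the method of parallel pencils of Davalo and Evans.
\end{abstract}

\maketitle
\tableofcontents

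\section{Introduction}

Let $\Gamma$ be a hyperbolic group. Anosov representations $\Gamma\to\SL(d,\R)$, introduced in \cite{Lab06,GW12}, extend the notion of convex cocompactness to higher rank. The most restrictive ones are the \emph{Borel Anosov} representations, for which all $d-1$ singular value gaps grow linearly with word length. The standard examples are Schottky groups and the Hitchin and Barbot representations of surface groups. This short list led to the following question, recorded in \cite[Section 7]{CT20}.

\begin{question}[Sambarino]\label{Q}
Is every Borel Anosov subgroup of $\SL(d,\R)$ virtually free or virtually a closed surface group?
\end{question}

Canary and Tsouvalas gave a positive answer for $d=3,4$ \cite{CT20}, and Tsouvalas did so for $d\equiv2\bmod4$ \cite{Tso20}. Dey extended this to all $d\neq5$ with $d\not\equiv0,\pm1\bmod8$ \cite{Dey22}, and Dey, Greenberg and Riestenberg treated all the real symplectic groups \cite{DGR23}. The last two results come from a property of the flag manifold: a circle of pairwise transverse flags cannot be enlarged. Evans and Riestenberg showed that this property can fail, by constructing higher dimensional transverse spheres in full flag manifolds \cite{ER25}. Their construction does not provide Anosov groups.

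\subsubsection{Our focus}
We construct Borel Anosov surface groups of arbitrarily large rank whose limit circles can be enlarged. A combination theorem then produces free products. In particular, Question \ref{Q} does not acquire a positive answer once $d$ is large.

\subsubsection{Strategy}
We start from a Borel Anosov flat bundle $B$ of odd rank. The bundle $B\oplus B\oplus\R$ is not Borel Anosov, since each Lyapunov exponent is repeated, and we deform it to separate the exponents. The first order terms of our deformation have no definite sign along the geodesic flow, and the gaps are opened by the much smaller second order terms. There are three problems to solve.
\begin{enumerate}
\item[(a)] How can the second order terms prevail over the first order ones?
\item[(b)] Can the resulting bundle be doubled again?
\item[(c)] Is some flag transverse to its entire limit set?
\end{enumerate}

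Our solution to (a) resembles the central device of Davalo and Evans \cite{DE25}. To build geometric structures, they replace the tangent pencil of a harmonic map by a different pencil, which is \emph{parallel}. Differentiating its quadrics along geodesics leaves a pointwise inequality, and a maximum principle supplies the sign. In our setting the tangent pencil acts as a scalar on each repeated eigenspace, so it cannot see the missing gap. We use a parallel quadric, chosen so that the first order terms drop out of its derivative. The sign of what remains again comes from a maximum principle; see Remark \ref{Rem:pencil}. Problem (b) is the main one. Its solution is a convexity estimate that passes this sign from each dimension to the next.

\subsection{Main Results}

\begin{mainthm}[Borel Anosov Free Products]\label{ThmA}
Let $k\geq3$ and $d=2^k-1$. For all integers $s\geq1$ and $r\geq0$, there are closed orientable surfaces $S_1,\dots,S_s$ of genus at least two and a Borel Anosov subgroup of $\SL(d,\R)$, contained in $\SO(2^{k-1},2^{k-1}-1)$, that is isomorphic to
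\[\pi_1S_1*\cdots*\pi_1S_s*F_r,\]
where $F_r$ is free of rank $r$. Consequently, Question \ref{Q} has a negative answer for each such $d$.
\end{mainthm}

Indeed, $\pi_1S_1*\Z$ contains a closed surface group and has infinitely many ends. The surface groups that we combine are given by the next result.

\begin{mainthm}[Non-maximal Limit Circles]\label{ThmB}
Let $S$ be a closed non-orientable hyperbolic surface and $k\geq3$. There are a Borel Anosov representation $\pi_1S\to\SO(2^{k-1},2^{k-1}-1)$ and a full isotropic flag that is transverse to every flag of its limit set.
\end{mainthm}

The inductive step involves the notion of a \emph{positive jet} on $B$ (Definition \ref{Def:jet}). This is a two-parameter deformation of $B\oplus\R$, to second order, along which certain second derivatives of Lyapunov exponents are positive for all invariant measures.

\begin{mainthm}[Doubling]\label{ThmC}
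Let $B$ be an orthogonal Anosov bundle of rank $n$ over $S$, in the sense of Definition \ref{Def:OA}, that carries a positive jet. Then $B\oplus B\oplus\R$ has arbitrarily small deformations $B'$ that are orthogonal Anosov bundles of rank $2n+1$ and carry positive jets. If some isotropic flag is transverse to the limit set of $B$, then $B'$ can be chosen with the same property.
\end{mainthm}

All of our dimensions are congruent to $-1$ modulo $8$. We do not settle the other dimensions $d\equiv0,\pm1\bmod8$.

\subsection{Techniques and Related Work}

\subsubsection{Parallel pencils}
Besides \cite{DE25}, parallel distributions of planes are used in \cite{BD25,BDL26} to nest cones and so prove the Anosov property for cyclic Higgs bundles. There, the gap is already present at the Fuchsian point. Here it is absent, and has to be created.

\subsubsection{Second variations}
The positive jet that starts our induction expresses the convexity of length along Weil-Petersson geodesics \cite{Wol87}, in the explicit form due to Wolf \cite{Wol12}. We include the computation. The closest construction to ours is that of Yao and Zhang \cite{YZ26}. They use a positive second variation at the Barbot representation, and tensor products, to obtain non-Hitchin Borel Anosov surface groups in $\SL(3k,\R)$. In their setting the first variation of the eigenvalues vanishes, while in ours it is the dominant term. Lemma \ref{Lem:coop} is a version for flows of Kingman's convexity of the Perron eigenvalue \cite{Kin61}.

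\subsubsection{Transverse flags}
The first transverse flag is found in dimension seven, using the split group $\Gtwo$ and a convexity argument modeled on the spherical Kirszbraun theorem \cite{Val45}. The passage from a transverse flag to a free product is due to Dey, Kapovich and Leeb \cite{DKL19}.

\subsection{Organization}
\begin{itemize}
\item Section \ref{Sec:prelim} collects facts on linear flows over the geodesic flow.
\item Section \ref{Sec:jets} defines positive jets and constructs one in rank three.
\item Section \ref{Sec:double} carries out the doubling, which solves (a) and (b).
\item Section \ref{Sec:flags} solves (c) and completes the proofs of the main theorems.
\end{itemize}

\section{Preliminaries}\label{Sec:prelim}

In this section, we recall the Anosov property in terms of flows and prove two perturbation lemmas. Throughout, $S$ is a closed \emph{non-orientable} hyperbolic surface. This choice removes the obstructions to deforming flat connections (Lemma \ref{Lem:H2}).

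\subsection{Anosov Flat Bundles}

Let $M=\mathrm T^1S$, with geodesic flow $\varphi$. A dot denotes the derivative along $\varphi$, and $\mu$ always denotes a $\varphi$-invariant probability measure. For a continuous function $f$ on $M$, write $f\succ0$ if $\int f\,d\mu>0$ for every $\mu$. In that case, for large $T$ the average of $f$ over time $T$ is everywhere positive. This average equals $f+\dot\kappa$, where $\kappa=\int_0^T(1-\frac tT)f\circ\varphi_t\,dt$. Hence
\begin{equation}\label{Eq:average}
f\succ0\quad\Longleftrightarrow\quad f+\dot\kappa>0\ \text{ for some }\kappa.
\end{equation}

A flat bundle $(E,\nabla)$ over $S$ pulls back to $M$, where parallel transport defines a linear flow. We write $D$ for the covariant derivative along $\varphi$. The holonomy of $E$ is Borel Anosov exactly when this flow has a continuous invariant dominated splitting into lines \cite{Lab06,GW12,BPS19}. Each continuous invariant line has a Lyapunov exponent, which is a function of $\mu$. By \eqref{Eq:average}, one line dominates another exactly when its exponent is larger for every $\mu$.

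Suppose that $B$ is Borel Anosov with holonomy in $\SO(m+1,m)$. Label its lines $L_m,\dots,L_{-m}$, from fastest to slowest. By uniqueness of the splitting, $L_i\perp L_j$ unless $i+j=0$. Thus $L_0$ is spacelike and has exponent zero.

\begin{definition}\label{Def:OA}
Such a flat bundle $B$ is an \textbf{orthogonal Anosov bundle} if $L_0$ has a continuous unit section $\nu$.
\end{definition}

Fix $o\in S$. The limit set of $B$, seen in the fiber $B_o$, consists of the isotropic flags
\[\xi^k(v)=L_m(v)\oplus\cdots\oplus L_{m-k+1}(v),\qquad 1\leq k\leq m,\]
for $v\in\mathrm T^1_oS$, completed by their orthogonals. Two isotropic flags are transverse if and only if their $k$-planes pair non-degenerately for each $k\leq m$. The flags $\xi(v)$ and $\xi(v')$ are transverse when $v\neq v'$.

\begin{lemma}\label{Lem:H2}
If $B$ is an orthogonal Anosov bundle, then $H^2(S,E)=0$ for $E=\R$, $B$ and $\mathsf{End}(B)$.
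\end{lemma}

\begin{proof}
By Poincar\'e duality, it suffices to show that $E\otimes\mathcal O$ has no flat section, where $\mathcal O$ is the orientation line bundle. Pull such a section back to $M$. It is bounded and flow-invariant, so its components in $L_i$ for $i\neq0$, and in $\mathsf{Hom}(L_i,L_j)$ for $i\neq j$, vanish. Every other component is a flow-invariant section of $\mathcal O$, because $L_0$ and $\mathsf{End}(L_i)$ are trivial. Such a component has constant norm, as $\varphi$ is transitive. It therefore vanishes, since $\mathcal O$ is non-trivial over $M$.
\end{proof}

\subsection{Normal Forms}

Let $E$ be an orthogonal flat bundle and $\Theta\in\Omega^1(S,\so(E))$. The connection $\nabla-\Theta$ is flat if and only if
\begin{equation}\label{Eq:flat}
d\Theta=Q(\Theta),\qquad\text{where }Q(\Theta)(X,Y)=[\Theta(X),\Theta(Y)].
\end{equation}
Its linear flow is given by $Dx=\theta x$, where $\theta(v)=\Theta(v)$ for $v\in M$.

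Suppose that over $M$ we have a continuous invariant splitting $E=W_m\oplus\cdots\oplus W_{-m}$, where $W_i$ dominates $W_{i-1}$, and $W_i\perp W_j$ unless $i+j=0$. Then $\so(E)$ is the sum of a block diagonal subbundle and an off-diagonal subbundle $\mathfrak n$. We write $O(k)$ for terms of degree at least $k$ in the parameters.

\begin{lemma}[Normal Form]\label{Lem:normal}
Let $\theta$ be a family of continuous sections of $\so(E)$, depending analytically on finitely many parameters and vanishing at the origin. Near the origin, there is a unique analytic family $\zeta$ of sections of $\mathfrak n$, vanishing at the origin and with $D\zeta$ continuous, such that
\begin{equation}\label{Eq:normal}
\theta^\flat:=e^{-\zeta}\theta e^{\zeta}-e^{-\zeta}De^{\zeta}=\theta-D\zeta-[\zeta,\theta]+\tfrac12[\zeta,D\zeta]+O(3)
\end{equation}
is block diagonal. The gauge transformation $e^\zeta$ maps solutions of $Dx=\theta^\flat x$ to solutions of $Dx=\theta x$.
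\end{lemma}

\begin{proof}
The bundle $\mathfrak n$ is the sum of a uniformly contracted and a uniformly expanded subbundle. Integrating along past or future orbits shows that $D$ is an isomorphism from the continuous sections of $\mathfrak n$ with continuous derivative onto all continuous sections. The linearization in $\zeta$ of the $\mathfrak n$-component of $\theta^\flat$ is $-D$, so the analytic implicit function theorem applies.
\end{proof}

Formula \eqref{Eq:normal} determines $\zeta$ and $\theta^\flat$ modulo $O(3)$ from $\theta$ modulo $O(3)$.

\subsection{Cooperative Systems}

We now study the equation $\dot x=Xx$ on the trivial bundle $M\times\R^2$, where
\[X=\begin{pmatrix}m_1&d_1\\d_2&m_2\end{pmatrix}\]
is continuous and $d_1,d_2>0$. We call such an $X$ \emph{cooperative}. Its key feature is that the diagonal entries only rescale the constant quadric $x_1x_2$:
\begin{equation}\label{Eq:quadric}
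(x_1x_2)^{\displaystyle\cdot}=(m_1+m_2)\,x_1x_2+d_1x_2^2+d_2x_1^2.
\end{equation}
The flow therefore maps the positive quadrant strictly into itself, however large $m_1-m_2$ may be. The same holds for the adjoint flow in negative time. By contraction of the Hilbert metric, these two flows have unique continuous invariant lines in the open quadrant. Write them as $\R(1,e^\alpha)$ and $\R(1,e^\beta)$. Then
\begin{equation}\label{Eq:riccati}
\dot\alpha=m_2-m_1-d_1e^\alpha+d_2e^{-\alpha},\qquad
\dot\beta=m_1-m_2-d_1e^{-\beta}+d_2e^{\beta}.
\end{equation}
The vectors $x^+=(1,e^\alpha)$ and $x^-=(e^\beta,-1)$ span invariant lines of $X$. With all integrals taken against $\mu$, the exponent $F$ of $x^+$ is
\begin{equation}\label{Eq:F}
F=\int(m_1+d_1e^\alpha)=\int(m_2+d_2e^{-\alpha})=\int(m_1+d_2e^\beta)=\int(m_2+d_1e^{-\beta}).
\end{equation}
The exponent of $x^-$ is $\int(m_1+m_2)-F$. It is smaller than $F$ by $\int(d_1e^\alpha+d_2e^{-\alpha})>0$, so the splitting is dominated. Set $\delta_j=\log d_j$, and define the positive functions
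\[p_1=\frac1{1+e^{\alpha+\beta}},\qquad p_2=1-p_1,\qquad J_1=d_1e^\alpha p_1,\qquad J_2=d_2e^{-\alpha}p_2.\]

\begin{lemma}[Variation of the Exponent]\label{Lem:coop}
Suppose that $X$ depends smoothly on a parameter, and let $\partial$ be the derivative in that parameter. Then $\alpha$ depends smoothly on it, and
\begin{align}
\partial F&=\int\sum_j\big(p_j\,\partial m_j+J_j\,\partial\delta_j\big),\label{Eq:first}\\
\partial^2F&=\int\sum_j\big(p_j\,\partial^2m_j+J_j\,\partial^2\delta_j\big)+\int\Big(J_1(\partial\delta_1+\partial\alpha)^2+J_2(\partial\delta_2-\partial\alpha)^2\Big).\label{Eq:second}
\end{align}
In particular, $F$ is convex along any path on which $m_1,m_2,\delta_1,\delta_2$ are affine.
\end{lemma}

\begin{proof}
The linearization of the equation for $\alpha$ is $w\mapsto\dot w+(d_1e^\alpha+d_2e^{-\alpha})w$. It is invertible, which gives the smoothness. From \eqref{Eq:riccati} one computes $\dot p_1=J_1-J_2$. Hence, whenever $\phi_2-\phi_1=\dot w$, integration by parts gives
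\[\int\phi_1=\int(p_1\phi_1+p_2\phi_2)+\int(J_2-J_1)w.\]
Apply this to $\phi_1=\partial^k(m_1+e^{\delta_1+\alpha})$, $\phi_2=\partial^k(m_2+e^{\delta_2-\alpha})$ and $w=\partial^k\alpha$, for $k=1,2$. In both cases the terms linear in $\partial^k\alpha$ cancel, and the stated formulas remain.
\end{proof}

\section{Positive Jets}\label{Sec:jets}

In this section, we formulate the inductive hypothesis and verify it for the Fuchsian bundle of rank three.

\subsection{The Definition}

Let $B$ be an orthogonal Anosov bundle of rank $2m+1$. Extend the form to $B\oplus\R\tau$ by $\la\tau,\tau\ra=-1$. For $b\in B$, let $\hat b$ be the skew endomorphism with $\hat b(\tau)=b$ and $\hat b(x)=\la b,x\ra\tau$ for $x\in B$. The bracket $[\hat b,\hat b']$ is the element $b\wedge b':x\mapsto\la b',x\ra b-\la b,x\ra b'$ of $\so(B)$.

A \emph{jet} on $B$ is a polynomial in two variables $g,y$ of the form
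\[\Theta=gP+y\hat a+g^2P'+gy\,\hat a'+y^2P'',\]
where $P,P',P''\in\Omega^1(S,\so(B))$ and $a,a'\in\Omega^1(S,B)$ are smooth, that satisfies \eqref{Eq:flat} modulo $O(3)$. Apply Lemma \ref{Lem:normal} with the blocks $L_i$ for $i\neq0$, and $L_0\oplus\R\tau$. The jet is invariant under $(y,\tau)\mapsto(-y,-\tau)$. So, modulo $O(3)$, the normal form $\theta^\flat$ acts
\begin{equation}\label{Eq:coeffs}
\text{on }L_i\text{ by }\ g\,r_i+g^2r_i'+y^2c_i,\qquad\text{and on }L_0\oplus\R\tau\text{ by }\ (y\,r+gy\,h)\,\hat\nu,
\end{equation}
for continuous functions $r_i,r_i',c_i,r,h$ on $M$.

\begin{definition}\label{Def:jet}
The jet is \textbf{positive} if $h\succ0$ and $c_i\succ0$ for $1\leq i\leq m$.
\end{definition}

Suppose that the jet is the Taylor polynomial of an analytic family of flat connections. The lines $L_i$ and $\R(\nu+\tau)$ then extend to invariant lines for small $g,y$. Call their exponents $\lambda_i$ and $\lambda_0$. Positivity means that, at the origin and for every $\mu$,
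\begin{equation}\label{Eq:intrinsic}
\partial_y^2\lambda_i>0\quad(1\leq i\leq m),\qquad\partial_g\partial_y\lambda_0>0.
\end{equation}

\subsection{The Fuchsian Jet}

Let $L=\R^{2,1}$, with the cross product defined by $\la x\times x',x''\ra=\det(x,x',x'')$. It satisfies $(x\times x')\times x''=\la x',x''\ra x-\la x,x''\ra x'$. Write $\Cr_x=x\times\cdot\,$. We model $\Ha^2$ on $\{\la p,p\ra=-1\}/\pm1$, so that $\pi_1S\subset\SO(2,1)$, and we let $B_0$ be the resulting flat bundle. We identify $\mathrm T_p\Ha^2$ with $p^\perp$, on which $I=\Cr_p$ is a rotation by a right angle.

Along the geodesic flow, $Dp=v$ and $Dv=p$. The lines of $B_0$ are $L_1=\R(p-v)$, $L_{-1}=\R(p+v)$ and $L_0=\R\nu$, where $\nu=-p\times v$. The section $\nu$ is unchanged when the representative $p$ is replaced by $-p$, so $B_0$ is an orthogonal Anosov bundle. Note that $\Cr_\nu$ is the identity on $L_1$.

Let $A\neq0$ be a traceless symmetric Codazzi tensor on $S$. Such tensors form the tangent space of Teichm\"uller space, which has dimension $-3\chi(S)>0$. Let $u$ be the solution of
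\begin{equation}\label{Eq:u}
2u-\Delta u=-\det A.
\end{equation}
The right side is non-negative and not identically zero, so $u>0$ by the strong maximum principle. Define $B_0$-valued $1$-forms on $S$ by
\[a(X)=IAX,\qquad b(X)=-u\,IX+du(IX)\,p.\]
Both are independent of the choice of representative $p$.

\begin{proposition}\label{Prop:base}
The following is a positive jet on $B_0$:
\[\Theta=g\,\Cr_a+y\,\hat a+(g^2+y^2)\,\Cr_b+2gy\,\hat b.\]
\end{proposition}

\begin{proof}
The maps $K_\pm(x)=\frac12(\Cr_x\pm\hat x)$ are commuting representations of the Lie algebra $(L,\times)$, and $\Theta=\sum_\pm K_\pm\big((g\pm y)a+(g\pm y)^2b\big)$. It is thus enough to study $za+z^2b$, with one parameter $z$.

\textbf{Step 1: Flatness.} Locally, $IA$ is a symmetric Codazzi tensor, so $da=0$. Put $\omega(X,Y)=\la IX,Y\ra$, so that $X\times Y=-\omega(X,Y)p$. Then $a(X)\times a(Y)=-\det A\;\omega(X,Y)p$. On the other hand, $d(p\times dp)=-2\omega p$ and $d(du\circ I)=-\Delta u\,\omega$. The tangential terms $-du\wedge I\,dp$ and $-(du\circ I)\wedge dp$ of $db$ cancel. Therefore $db=(2u-\Delta u)\,\omega p$, and \eqref{Eq:u} gives $db(X,Y)=a(X)\times a(Y)$.

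\textbf{Step 2: Positivity.} Write $a(v)=r\nu+\sigma v$, and let $\chi=\frac12\int_\R e^{-|t|}\sigma\circ\varphi_t\,dt$, so that $\chi-\ddot\chi=\sigma$. The functions $\sigma$ and $\chi$ change sign with $p$, which is harmless. The section $\zeta_1=\chi p-\dot\chi v$ satisfies $D\zeta_1=\sigma v$, so it is the linear term of $\zeta$ in Lemma \ref{Lem:normal}. By \eqref{Eq:normal}, the normal form is $(zr+z^2w)\nu+O(3)$, with
\[w=\big\la b(v)-\zeta_1\times a(v)+\tfrac12\zeta_1\times\sigma v,\ \nu\big\ra=u+\tfrac12\chi\sigma.\]
Hence $\int w\,d\mu=\int\big(u+\frac12\chi^2+\frac12\dot\chi^2\big)d\mu>0$. Substituting $z=g\pm y$ gives $c_1=w$ and $h=2w$.
\end{proof}

\section{Doubling}\label{Sec:double}

In this section, $B$ is an orthogonal Anosov bundle of rank $2m+1$ with a positive jet $\Theta$. We construct $B'$ and its jet together, from a single family of flat connections on $B\oplus B\oplus\R\oplus\R$.

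\subsection{A Family of Flat Connections}

Let $U$ be a Euclidean plane with orthonormal basis $f_1,f_2$, and let $G$ exchange $f_1$ and $f_2$. Let $T$ be a negative definite plane with orthonormal basis $\tau_1,\tau_2$. Set
\[V=(B\otimes U)\oplus T.\]
For $w\in B\otimes U$, let $w^{(j)}\in\so(V)$ send $\tau_j$ to $w$, send $x\in B\otimes U$ to $\la w,x\ra\tau_j$, and kill the other basis vector of $T$. For $X\in\so(B)$ and $b\in B$, consider the substitution $\Phi$ given by
\begin{align*}
g^jX&\longmapsto g^j\,X\otimes G^j&&(j=1,2),\\
y^2X&\longmapsto X\otimes\diag(y_1^2,y_2^2),\\
g^jy\,\hat b&\longmapsto g^j\big(y_1(b\otimes G^jf_1)^{(1)}+y_2(b\otimes G^jf_2)^{(2)}\big)&&(j=0,1).
\end{align*}
It turns polynomials in $(g,y)$ into $\so(V)$-valued polynomials in $(g,y_1,y_2)$, and it commutes with $\nabla$.

The map $\Phi$ preserves brackets modulo $O(3)$. Only brackets of two linear terms need checking. Those involving $gX$ are immediate. For the others,
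\[[(b\otimes f_j)^{(j)},(b'\otimes f_j)^{(j)}]=(b\wedge b')\otimes\mathrm{pr}_{f_j},\qquad[(b\otimes f_1)^{(1)},(b'\otimes f_2)^{(2)}]=0,\]
where $\mathrm{pr}_{f_j}$ is the orthogonal projection to $f_j$. Hence $\Phi(\Theta)$ satisfies \eqref{Eq:flat} modulo $O(3)$.

The image of $\Phi$ is invariant under three \emph{symmetries}, each acting on both $V$ and the parameters. For $j=1,2$, the symmetry $\iota_j$ changes the signs of $\tau_j$ and $y_j$. The symmetry $\iota_3$ exchanges the indices $1$ and $2$ in $f_j$, $\tau_j$ and $y_j$.

\begin{lemma}\label{Lem:family}
There is an analytic family $\widetilde\Theta(g,y_1,y_2)=\Phi(\Theta)+O(3)$ of smooth $1$-forms, invariant under the symmetries, such that $\nabla-\widetilde\Theta$ is flat.

When $B=B_0$, the family can also be chosen with the following property. Let $\mathfrak g\subset\so(V)$ be an $\SO(2,1)$-invariant subalgebra. At any small parameter where $\Phi(\Theta)$ takes values in $\mathfrak g$, so does $\widetilde\Theta$.
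\end{lemma}

\begin{proof}
The flat bundle $\so(V)$ is a direct sum of terms $E\otimes N$, where $E$ is one of $\so(B)$, $\Sym^2B$, $B$, $\R$, and $N$ is a vector space on which the symmetries act. By Lemma \ref{Lem:H2} and Hodge theory, $d:\Omega^1(S,E)\to\Omega^2(S,E)$ has a right inverse that is a pseudodifferential operator of order $-1$. Letting these operators act on the factors $E$, we obtain a right inverse $R$ for $\so(V)$ that commutes with the symmetries. In the H\"older space $C^{1,1/2}$, solve
\[\eta=R\big(Q(\Phi(\Theta)+\eta)-d\Phi(\Theta)\big)\]
by the contraction principle. The unique small solution is analytic in the parameters and invariant under the symmetries, and it is $O(3)$. Since $R$ gains a derivative, $\eta$ and its derivatives in the parameters are smooth. Then $\widetilde\Theta=\Phi(\Theta)+\eta$ satisfies \eqref{Eq:flat}.

When $B=B_0$, use the isotypic decomposition of $\so(V)$ under $\SO(2,1)$ instead. Then $R$ preserves the forms with values in any invariant subspace, so the iteration stays among $\mathfrak g$-valued forms.
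\end{proof}

Fix a small $\eps>0$, and restrict the family to the surface
\begin{equation}\label{Eq:param}
g=\eps e^{-2s},\qquad y_1=2\eps e^{s}\cosh t,\qquad y_2=2\eps e^s\sinh t.
\end{equation}
At $t=0$, the symmetry $\iota_2$ shows that $\tau_2$ is parallel.

\begin{definition}\label{Def:double}
The \textbf{double} $B'=B'_\eps$ is the bundle $(B\otimes U)\oplus\R\tau_1$ with the connection $\nabla-\widetilde\Theta(\eps,2\eps,0)$.
\end{definition}

Thus \eqref{Eq:param} gives an analytic family of flat connections on $B'\oplus\R\tau_2$, invariant under $(t,\tau_2)\mapsto(-t,-\tau_2)$. Its Taylor polynomial of degree two at $(s,t)=(0,0)$ is a jet $\Theta'$ on $B'$, with $(s,t)$ in the role of $(g,y)$.

\subsection{The Block Systems}\label{Subsec:blocks}

Apply Lemma \ref{Lem:normal} to $\widetilde\Theta$, with the blocks
\[W_i=L_i\otimes U\quad(i\neq0),\qquad W_0=(\nu\otimes U)\oplus T.\]
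The substitution $\Phi$ respects brackets, the derivative $D$, and the decomposition into diagonal and off-diagonal parts. So the normal form of $\widetilde\Theta$ is the image of \eqref{Eq:coeffs} under $\Phi$, modulo $O(3)$.

A further gauge transformation $\exp\Phi(y^2\zeta'+gy\,\zeta''\hat\nu)$, with $\zeta'$ a diagonal section of $\so(B)$ and $\zeta''$ a function, adds arbitrary flow derivatives to $c_i$ and $h$. By \eqref{Eq:average}, we may therefore assume that
\[c_1,\dots,c_m>0\quad\text{and}\quad h>0\quad\text{everywhere on }M.\]
The total gauge transformation is analytic, respects the symmetries, and is the identity at the origin. In all estimates below, the constants are independent of $\eps$, of $\mu$, and of the point of $M$.

\subsubsection{The blocks $W_i$ for $i>0$}
The flow on $W_i$ is the tensor product of the flow on $L_i$ with a system on $M\times U$. The generator of this system is
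\[X_i=g\,r_iG+g^2r_i'+c_i\,\diag(y_1^2,y_2^2)+O(3).\]
Pass to the basis $f_\pm=(f_1\pm f_2)/\sqrt2$, in which $G$ is diagonal, and put $z_\pm=y_1^2\pm y_2^2$. By $\iota_1$ and $\iota_2$, the matrix $X_i$ is an analytic function of $(g,z_+,z_-)$. By $\iota_3$, its off-diagonal entries are odd in $z_-$. Hence
\begin{equation}\label{Eq:Xi}
X_i=\begin{pmatrix}m_1&z_-k_1\\z_-k_2&m_2\end{pmatrix},
\end{equation}
where $m_j$ and $k_j$ are analytic in $(g,z_+,z_-)$. At the origin, $m_j=0$ and $\partial_{z_+}m_j=k_j=c_i/2$. On the surface \eqref{Eq:param},
\begin{equation}\label{Eq:z}
z_-=4\eps^2e^{2s},\qquad z_+=4\eps^2e^{2s}\cosh2t.
\end{equation}
So $X_i$ is cooperative for small $\eps$.

\subsubsection{The block $W_0$}
Let $\sigma_x=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\sigma_z=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$. Identify $W_0$ with the space $\R^2\otimes\R^2$ of $2\times2$ matrices, with quadratic form $-\det$, by
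\[\nu\otimes f_1=\sigma_z,\qquad\nu\otimes f_2=\sigma_x,\qquad\tau_1=1,\qquad\tau_2=\sigma_z\sigma_x.\]
Each element of $\so(W_0)$ is $w\mapsto Xw+wY^{\mathsf T}$ for a unique pair $(X,Y)$ of traceless matrices. Direct multiplication shows that
\begin{align*}
(\nu\otimes f_1)^{(1)}&=\tfrac12(\sigma_z,\sigma_z),&(\nu\otimes f_2)^{(2)}&=\tfrac12(\sigma_z,-\sigma_z),\\
(\nu\otimes f_2)^{(1)}&=\tfrac12(\sigma_x,\sigma_x),&(\nu\otimes f_1)^{(2)}&=\tfrac12(-\sigma_x,\sigma_x).
\end{align*}
The first component of the generator on $W_0$ is therefore
\[X=\tfrac12(y_1+y_2)\,r\,\sigma_z+\tfrac12g(y_1-y_2)\,h\,\sigma_x+O(3).\]
On the surface \eqref{Eq:param}, this becomes
\begin{equation}\label{Eq:X0}
X(s,t)=\eps e^{s+t}\,r\,\sigma_z+\eps^2e^{-(s+t)}\,h\,\sigma_x+O(\eps^3).
\end{equation}
The derivatives of order at most two in $(s,t)$ of the error term are also $O(\eps^3)$. The symmetry $\iota_2$ acts on $W_0$ by transposition, so the second component is $Y(s,t)=X(s,-t)$. Both components are cooperative for small $\eps$.

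The surface \eqref{Eq:param} was chosen for two reasons. The factor $z_-$ in \eqref{Eq:Xi} is independent of $t$, and the leading part of \eqref{Eq:X0} depends only on $s+t$.

\subsection{Positivity of the New Jet}

\begin{theorem}\label{Thm:double}
For all sufficiently small $\eps>0$, the double $B'$ is an orthogonal Anosov bundle of rank $4m+3$, and the jet $\Theta'$ is positive.
\end{theorem}

\begin{proof}
\textbf{Step 1: The Anosov property.} Each $W_i$ with $i>0$ has a dominated splitting into two lines, as $X_i$ is cooperative. The same holds for its dual $W_{-i}$.

Let $x^\pm(s,t)$ span the invariant lines of $X(s,t)$, and let $\pm F(s,t)$ be their exponents. The four lines $x^\pm(s,t)\otimes x^\pm(s,-t)$ of $W_0$ are invariant. At $t=0$, the part of $W_0$ lying in $B'$ is the space of symmetric matrices. It is spanned by
\[x^+\otimes x^+,\qquad x^+\otimes x^-+x^-\otimes x^+,\qquad x^-\otimes x^-,\]
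with exponents $2F$, $0$, $-2F$, and $F>0$.

The exponents in each block differ by $O(\eps)$ from the corresponding exponent of $B$. So the blocks still dominate one another in order, and $B'$ is Borel Anosov. Its holonomy lies in $\SO(2m+2,2m+1)$. Its middle line has a unit section $\nu'$, which we choose so that $\nu'+\tau_2$ is proportional to $x^+\otimes x^-$.

We now verify \eqref{Eq:intrinsic} for the family \eqref{Eq:param}.

\textbf{Step 2: The lines in $W_i$, for $i>0$.} Let $F_i^+>F_i^-$ be the exponents of $X_i$. Since $X_i=O(\eps)$, they are $O(\eps)$. As $J_1\leq d_1e^\alpha$ and $J_2\leq d_2e^{-\alpha}$, formula \eqref{Eq:F} gives $\int(J_1+J_2)=O(\eps)$.

By \eqref{Eq:z}, the matrix $X_i$ depends on $t$ only through $z_+$. At the origin, $\partial_tz_+=0$ and $\partial_t^2z_+=16\eps^2$. Moreover, $\partial_{z_+}m_j=c_i/2+O(\eps)$ and $\partial_{z_+}\delta_j=\partial_{z_+}\log k_j=O(1)$. So \eqref{Eq:first} yields
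\[\partial_t^2F_i^+=16\eps^2\Big(\tfrac12\int c_i+O(\eps)\Big).\]
Since $F_i^++F_i^-=\int(m_1+m_2)$, the same formula holds for $F_i^-$. Both second derivatives are positive for small $\eps$.

\textbf{Step 3: Reduction in $W_0$.} The fastest line of $W_0$ has exponent $F(s,t)+F(s,-t)$. The continuation of $\R(\nu'+\tau_2)$ has exponent $F(s,t)-F(s,-t)$. It remains to show that
\begin{equation}\label{Eq:goal}
\partial_t^2F>0\quad\text{and}\quad\partial_s\partial_tF>0\qquad\text{at }(s,t)=(0,0).
\end{equation}
Write $m_1=-m_2=m_0$ for the diagonal entries of $X$, and put $d_0=\eps^2h$. By \eqref{Eq:X0},
\begin{equation}\label{Eq:entries}
m_0=\eps e^{s+t}r+O(\eps^3),\qquad\delta_j=\log d_0-(s+t)+O(\eps),
\end{equation}
with the same error bounds for the first two derivatives. From now on, all quantities are evaluated at the origin.

We need two consequences of the convexity in Lemma \ref{Lem:coop}. First, multiply $d_1$ and $d_2$ by $e^\kappa$. The exponent is convex in $\kappa$, and its derivative at $\kappa=0$ is $\int(J_1+J_2)$. For $0\leq\kappa\leq|\log\eps|$, the generator and hence the exponent are $O(\eps)$. Therefore
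\begin{equation}\label{Eq:log}
\int(J_1+J_2)=O\big(\eps/|\log\eps|\big).
\end{equation}

Second, multiply $m_0$ by $\kappa\in[0,1]$. The exponent is again convex in $\kappa$, and its derivative at $\kappa=1$ is $\int(p_1-p_2)m_0$. At $\kappa=0$, the exponent is at most $\int\max(d_1,d_2)$, as one sees from the growth of $x_1+x_2$. At $\kappa=1$, averaging the four expressions in \eqref{Eq:F} gives
\[F\geq\int\min(d_1,d_2)\,\frac{\cosh\alpha+\cosh\beta}2.\]
Let $N=\max(|\alpha|,|\beta|)$. We conclude that, for some constant $C$,
\begin{equation}\label{Eq:A}
\int(p_1-p_2)m_0\geq\int d_0\Big((1-C\eps)\frac{1+\cosh N}2-(1+C\eps)\Big).
\end{equation}

\textbf{Step 4: A lower bound.} Let $\partial$ be either $\partial_t$ or $\frac12(\partial_s+\partial_t)$. By \eqref{Eq:entries},
\[\partial^2m_0=m_0+O(\eps^3),\qquad\partial\delta_j=-1+O(\eps),\qquad\partial^2\delta_j=O(\eps).\]
We bound the terms of \eqref{Eq:second}. By \eqref{Eq:log}, the terms $J_j\,\partial^2\delta_j$ contribute $o(\eps^2)$. Whatever the value of $\partial\alpha$,
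\[(\partial\delta_1+\partial\alpha)^2+(\partial\delta_2-\partial\alpha)^2\geq\tfrac12(\partial\delta_1+\partial\delta_2)^2=2+O(\eps).\]
Also, $J_1=d_1/(e^{-\alpha}+e^\beta)$ and $J_2=d_2/(e^\alpha+e^{-\beta})$ are both at least $\frac12(1-C\eps)d_0e^{-N}$. Combining these bounds with \eqref{Eq:A}, and enlarging $C$, we find
\[\partial^2F\geq\int d_0\Big((1-C\eps)\Big(\frac{1+\cosh N}2+e^{-N}\Big)-(1+C\eps)\Big)-o(\eps^2).\]
Now $\frac{1+\cosh N}2+e^{-N}=\frac12+\frac14e^N+\frac54e^{-N}\geq\frac{1+\sqrt5}2>\frac32$. Hence, for small $\eps$,
\begin{equation}\label{Eq:lower}
\partial^2F\geq\tfrac12\eps^2\min_Mh-o(\eps^2).
\end{equation}
This proves the first inequality of \eqref{Eq:goal}.

\textbf{Step 5: The mixed derivative.} Let $\bar\partial=\frac12(\partial_s-\partial_t)$. By \eqref{Eq:entries}, $\bar\partial m_0$ and $\bar\partial^2m_0$ are $O(\eps^3)$, while $\bar\partial\delta_j$ and $\bar\partial^2\delta_j$ are $O(\eps)$. By \eqref{Eq:riccati}, the function $w=\bar\partial\alpha$ satisfies
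\[\dot w=-(d_1e^\alpha+d_2e^{-\alpha})\,w-2\bar\partial m_0-d_1e^\alpha\,\bar\partial\delta_1+d_2e^{-\alpha}\,\bar\partial\delta_2.\]
At a point where $|w|$ is maximal, $\dot w=0$. Since $d_1e^\alpha+d_2e^{-\alpha}\geq2\sqrt{d_1d_2}\geq\eps^2\min h$, it follows that $w=O(\eps)$. Then \eqref{Eq:second} and \eqref{Eq:log} give
\[\bar\partial^2F=O(\eps^3)+O(\eps)\int(J_1+J_2)=o(\eps^2).\]
Finally, $\partial_s\partial_tF=\big(\frac12(\partial_s+\partial_t)\big)^2F-\bar\partial^2F$. This is positive by \eqref{Eq:lower}, which completes the proof of \eqref{Eq:goal}.
\end{proof}

\section{Transverse Flags}\label{Sec:flags}

In this section, we show that the double of $B_0$ has a flag transverse to its limit set, and that doubling preserves this property. We then deduce the main theorems.

Both arguments use the location of the limit flags of $B'$, which we read off from \S\ref{Subsec:blocks}. Let $\mathcal Q\subset U$ be the closed quadrant spanned by $f_+$ and $f_-$. The fastest line of $W_i$ is $L_i\otimes f$ for some $f\in\mathcal Q$. The fastest line of $W_0$ is spanned by $x^+\otimes x^+$, which is a positive multiple of
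\begin{equation}\label{Eq:arc}
\ell_\phi=\tau_1+\nu\otimes(\cos\phi\,f_1+\sin\phi\,f_2)\qquad\text{for some }\phi\in[0,\pi].
\end{equation}
Up to a gauge transformation that is $O(\eps)$-close to the identity, the limit flag of $B'$ at $v$ therefore consists of the subspaces
\begin{equation}\label{Eq:limit}
\xi^{k-1}\otimes U+\xi^k\otimes f^{[k]},\qquad\xi^k\otimes U\qquad(1\leq k\leq m),\qquad\xi^m\otimes U+\R\ell_\phi.
\end{equation}
Here $\xi=\xi(v)$ is the limit flag of $B$, and each $f^{[k]}$ is a unit vector in $\mathcal Q$.

\subsection{The Inductive Step}

\begin{proposition}\label{Prop:inherit}
If an isotropic flag $E$ is transverse to the limit set of $B$, then for small $\eps$ some isotropic flag is transverse to the limit set of $B'$.
\end{proposition}

\begin{proof}
For $v\in\mathrm T^1_oS$, the orthogonal complement of $\xi^m(v)\oplus E^m$ is a spacelike line. Let $n(v)$ be its unit vector congruent to $\nu(v)$ modulo $\xi^m(v)$. The class of $n(v)$ in the line $(E^m)^\perp/E^m$ is a unit vector that depends continuously on $v$. So it is constant, and we let $n$ represent it. Define the isotropic flag $E'$ by the subspaces
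\[E^{k-1}\otimes U+E^k\otimes f_1,\qquad E^k\otimes U\qquad(1\leq k\leq m),\qquad E^m\otimes U+\R(\tau_1-n\otimes f_2).\]

Fix $v$. By transversality, there are dual bases of $\xi^m(v)$ and $E^m$ adapted to the two flags. We may also replace both $\nu(v)$ and $n$ by $n(v)$ without changing the subspaces. The pairing between each subspace in \eqref{Eq:limit} and the corresponding subspace of $E'$ is then block diagonal. Each block is an identity matrix, or one of the numbers
\[\la f^{[k]},f_1\ra\geq\tfrac1{\sqrt2},\qquad\la\ell_\phi,\tau_1-n(v)\otimes f_2\ra=-1-\sin\phi\leq-1.\]
So $E'$ is transverse to every flag of the form \eqref{Eq:limit}. These flags form a compact set that does not depend on $\eps$, and transversality is an open condition.
\end{proof}

\subsection{The \texorpdfstring{$\Gtwo$}{G2'} Case}

Let $B_1$ be the double of $B_0$, formed with the jet of Proposition \ref{Prop:base} and the second part of Lemma \ref{Lem:family}. Identify $U$ with $\C$ by $f_1=1$ and $f_2=i$. The model fiber of $B_1$ is then $L_\C\oplus\R\tau_1$, and we write its elements as $(z,\varsigma)$. Choose an orthonormal basis of $L$ with $e_0$ timelike, $e_1\times e_0=e_2$ and $e_1\times e_2=e_0$. In the coordinates $z_j=x_j+iy_j$, consider the $3$-form
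\[\Omega=\mathrm{Re}(dz_0\wedge dz_1\wedge dz_2)-d\varsigma\wedge(dx_1\wedge dy_1+dx_2\wedge dy_2-dx_0\wedge dy_0).\]
Its stabilizer is the split group $\Gtwo\subset\SO(4,3)$, which contains $\SU(2,1)$. We use the following standard facts; see \cite[Sections 2.1 and 5.2]{DE25}.
\begin{itemize}
\item The group $\Gtwo$ acts transitively on null lines.
\item A full flag of $\Gtwo$ is a line $\ell$ inside an \emph{annihilator photon} $\omega$, that is, an isotropic plane with $\Omega(\omega,\omega,\cdot)=0$. It determines an isotropic flag $\ell\subset\omega\subset\mathsf{Ann}(\ell)$.
\item Two such isotropic flags are transverse as soon as their lines, and their planes, pair non-degenerately. Indeed, both pairs of parabolic subgroups are then opposite.
\end{itemize}
For every null vector $n\in L_\C$, the plane $\C n$ is an annihilator photon, directly from the formula for $\Omega$.

\begin{lemma}\label{Lem:G2}
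The holonomy of $B_1$ lies in $\Gtwo$.
\end{lemma}

\begin{proof}
For $w\in L_\C$, define
\[A_w(z,\varsigma)=\big(2\varsigma w+i\,\overline{w\times z},\ 2\,\mathrm{Re}\la z,\bar w\ra\big),\]
where $\times$ and $\la\cdot,\cdot\ra$ are extended complex bilinearly. We claim that $A_w$ annihilates $\Omega$. The map $w\mapsto A_w$ is $\R$-linear and $\SU(2,1)$-equivariant, and the orbit of $e_1$ spans $L_\C$ over $\R$. So we may take $w=e_1$.

This operator acts on the coordinates by $\varsigma\mapsto2x_1$, $x_1\mapsto2\varsigma$, $y_1\mapsto0$, $z_0\mapsto i\bar z_2$ and $z_2\mapsto i\bar z_0$. Put $\omega'=dx_2\wedge dy_2-dx_0\wedge dy_0$ and $dz_2\wedge dz_0=\omega''+i\omega'''$. Then $\omega'\mapsto2\omega''$, $\omega''\mapsto2\omega'$ and $\omega'''\mapsto0$. Since
\[\Omega=dx_1\wedge\omega''-dy_1\wedge\omega'''-d\varsigma\wedge dx_1\wedge dy_1-d\varsigma\wedge\omega',\]
the claim follows.

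Substituting the jet of Proposition \ref{Prop:base} in the definition of $\Phi$ gives
\[\Phi(\Theta)(\eps,2\eps,0)=\eps A_a+\eps^2(3\,\Cr_b+2A_{ib}),\]
where $\Cr_b$ acts complex linearly on $L_\C$. This form takes values in $\mathfrak g_2'$, so the same is true of $\widetilde\Theta(\eps,2\eps,0)$ by Lemma \ref{Lem:family}. Hence $\Omega$ is parallel.
\end{proof}

\begin{remark}[The Parallel Pencils]\label{Rem:pencil}
The maps sending $X\in\mathrm T_p\Ha^2$ to $\Cr_{p\times X}$, $A_{p\times X}$ and $A_{i\,p\times X}$ are $\SO(2,1)$-equivariant. They therefore define three parallel pencils along the Fuchsian plane in the symmetric space of $\Gtwo$. The first is the tangent pencil. On the plane $W_1=\C(p-v)$, the operators $\Cr_\nu$, $A_\nu$ and $A_{i\nu}$ act as $1$, $G$ and $\diag(1,-1)$ in the basis $f_1,f_2$. We deform along the second pencil. The quadric of the third pencil is, up to scale, the quadric of \eqref{Eq:quadric} in the basis $f_\pm$. The last two operators anticommute on $W_1$, which is why the first order terms do not affect the sign in \eqref{Eq:quadric}.
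\end{remark}

\begin{proposition}\label{Prop:seven}
For small $\eps$, some isotropic flag is transverse to the limit set of $B_1$.
\end{proposition}

\begin{proof}
By Lemma \ref{Lem:G2}, the limit flags are flags of $\Gtwo$, since they are limits of attracting flags of elements of $\Gtwo$. We construct a suitable line, and then an annihilator photon containing it.

\textbf{Step 1: The limit curve.} Assume that $e_0$ represents $o$. Write vectors as pairs $(P,N)$, with $P\in\C e_1\oplus\C e_2$ and $N\in\C e_0\oplus\R\tau_1$. The quadratic form is $|P|^2-|N|^2$, for Euclidean products that we denote by a dot. By \eqref{Eq:limit}, the limit line at $v$ is spanned by a continuous null vector $\gamma(v)=(P(v),N(v))$ with $|P|=|N|=1$ and
\[P(v)=-e^{i\psi(v)}v+O(\eps),\qquad N(v)=e^{i\psi(v)}e_0+O(\eps),\qquad|\psi(v)|\leq\tfrac\pi4.\]

For $v\neq v'$, the product $\la\gamma(v),\gamma(v')\ra$ is non-zero by transversality. Its sign is constant, as the space of distinct pairs on a circle is connected. Among three equally spaced vectors $v$, two have $|\psi-\psi'|\leq\frac\pi4$. Their product is $-\frac32\cos(\psi-\psi')+O(\eps)$. So the sign is negative.

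\textbf{Step 2: The line.} Let $P_0=(e_1+ie_2)/\sqrt2$, so that $P_0\cdot P(v)\leq1/\sqrt2+O(\eps)<1$. The convex hull of the curve $\gamma$ is compact. We claim that it misses the closed convex cone $\{|N|\leq P_0\cdot P\}$. For a point of the curve, this is the inequality just stated. For a non-trivial convex combination of distinct points, Step 1 gives $|N|>|P|$.

Separate these two convex sets by a linear functional. A non-zero functional that is non-negative on the cone is a positive multiple of $P_0\cdot P-N_0\cdot N$, with $|N_0|\leq1$. We obtain $N_0$ such that
\begin{equation}\label{Eq:invisible}
N_0\cdot N(v)>P_0\cdot P(v)\qquad\text{for all }v.
\end{equation}

Write $N_0=ze_0+\varsigma\tau_1$. We have $e_0\cdot N(v)>\frac12$ and $|\tau_1\cdot N(v)|\leq C\eps$. If $|\varsigma|>4C\eps$, replace $N_0$ by $(z+\varsigma^2/2)e_0$. This vector still has norm at most one, and the left side of \eqref{Eq:invisible} increases by at least $\varsigma^2/4-C\eps|\varsigma|>0$. So we may assume that $|\varsigma|\leq4C\eps$. Adding a non-negative multiple of $e_0$, we may also assume that $|N_0|=1$. Then $\ell=\R(P_0,N_0)$ is a null line, and by \eqref{Eq:invisible} it is orthogonal to no limit line.

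\textbf{Step 3: The plane.} The line $\ell$ is $O(\eps)$-close to $\R n$, for a null vector $n=P_0+z'e_0$ with $|z'|=1$. The Hermitian product of $n$ with $e_0-v$ has modulus at least $1-1/\sqrt2$. So the annihilator photon $\C n$ pairs with $\C(e_0-v)$ non-degenerately, uniformly in $v$ and $z'$.

By transitivity and compactness, there is an element of $\Gtwo$, tending to the identity with $\eps$, that sends $\R n$ to $\ell$. It sends $\C n$ to an annihilator photon $\omega\supset\ell$. By \eqref{Eq:limit}, the limit plane at $v$ is $O(\eps)$-close to $\C(e_0-v)$. For small $\eps$, the plane $\omega$ thus pairs non-degenerately with every limit plane, and $(\ell,\omega)$ defines the desired flag.
\end{proof}

\subsection{Proofs of the Main Theorems}

Theorem \ref{ThmC} is the combination of Theorem \ref{Thm:double} and Proposition \ref{Prop:inherit}.

\begin{proof}[Proof of Theorem \ref{ThmB}]
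The bundle $B_0$ carries a positive jet by Proposition \ref{Prop:base}. By Theorem \ref{Thm:double} and Proposition \ref{Prop:seven}, its double $B_1$ is an orthogonal Anosov bundle of rank $7$, with a positive jet and a flag transverse to its limit set. Applying Theorem \ref{ThmC} repeatedly gives such a bundle in each rank $2^k-1$ with $k\geq3$.
\end{proof}

We use the combination theorem of Dey, Kapovich and Leeb in the following case.

\begin{theorem}[{\cite{DKL19}}]\label{Thm:DKL}
Let $\Gamma_1,\dots,\Gamma_n$ be residually finite Borel Anosov subgroups of $\SL(d,\R)$. Suppose that for $i\neq j$, every limit flag of $\Gamma_i$ is transverse to every limit flag of $\Gamma_j$. Then there are finite index subgroups $\Gamma_i'<\Gamma_i$ that generate a Borel Anosov subgroup isomorphic to $\Gamma_1'*\cdots*\Gamma_n'$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Take a representation from Theorem \ref{ThmB}, with limit set $\Lambda$ and transverse flag $E$. Anosov representations have finite kernel, so it is faithful. Let $\Gamma$ be the image of the fundamental group of the orientation cover of $S$.

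Choose isotropic flags $E_1,\dots,E_s$ and $E_1^\pm,\dots,E_r^\pm$ that are pairwise transverse, and transverse to $E$. In $\SO(2^{k-1},2^{k-1}-1)$, choose elements $g_i$ and $h_j$ with distinct positive eigenvalues as follows. The element $g_i$ has attracting flag $E_i$ and repelling flag $E$. The element $h_j$ has attracting flag $E_j^+$ and repelling flag $E_j^-$.

The set $\Lambda$ is compact and transverse to $E$, so $g_i^n\Lambda$ converges to $E_i$ as $n\to\infty$. For large $n$, the groups $g_i^n\Gamma g_i^{-n}$ and $\la h_j\ra$ therefore satisfy the hypotheses of Theorem \ref{Thm:DKL}. Their finite index subgroups are closed orientable surface groups and infinite cyclic groups, respectively, and the result follows.
\end{proof}

\begin{thebibliography}{BDL26}

\bibitem[BPS19]{BPS19} J. Bochi, R. Potrie, and A. Sambarino. Anosov representations and dominated splittings. \emph{J. Eur. Math. Soc.} 21 (2019).

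\bibitem[BD25]{BD25} S. Bronstein and C. Davalo. Anosov deformations of Barbot representations. Preprint, 2025.

\bibitem[BDL26]{BDL26} S. Bronstein, C. Davalo, and Q. Li. Anosov representations from cyclic Higgs bundles. arXiv:2611.14302.

\bibitem[CT20]{CT20} R. Canary and K. Tsouvalas. Topological restrictions on Anosov representations. \emph{J. Topol.} 13 (2020). arXiv:1904.02002.

\bibitem[DE25]{DE25} C. Davalo and P. Evans. $\Gtwo$-Slodowy slices I: Geometric structures. arXiv:2510.12757.

\bibitem[Dey22]{Dey22} S. Dey. On Borel Anosov subgroups of $\mathrm{SL}(d,\R)$. arXiv:2208.02109.

\bibitem[DGR23]{DGR23} S. Dey, Z. Greenberg, and J. M. Riestenberg. Restrictions on Anosov subgroups of $\mathrm{Sp}(2n,\R)$. arXiv:2304.13564.

\bibitem[DKL19]{DKL19} S. Dey, M. Kapovich, and B. Leeb. A combination theorem for Anosov subgroups. \emph{Math. Z.} 293 (2019). arXiv:1805.07374.

\bibitem[ER25]{ER25} P. Evans and J. M. Riestenberg. Transverse spheres in flag manifolds. Preprint, 2025.

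\bibitem[GW12]{GW12} O. Guichard and A. Wienhard. Anosov representations: domains of discontinuity and applications. \emph{Invent. Math.} 190 (2012).

\bibitem[Kin61]{Kin61} J. F. C. Kingman. A convexity property of positive matrices. \emph{Quart. J. Math.} 12 (1961).

\bibitem[Lab06]{Lab06} F. Labourie. Anosov flows, surface groups and curves in projective space. \emph{Invent. Math.} 165 (2006).

\bibitem[Tso20]{Tso20} K. Tsouvalas. On Borel Anosov representations in even dimensions. \emph{Comment. Math. Helv.} 95 (2020). arXiv:1909.13034.

\bibitem[Val45]{Val45} F. A. Valentine. A Lipschitz condition preserving extension for a vector function. \emph{Amer. J. Math.} 67 (1945).

\bibitem[Wol12]{Wol12} M. Wolf. The Weil-Petersson Hessian of length on Teichm\"uller space. \emph{J. Differential Geom.} 91 (2012). arXiv:0902.0203.

\bibitem[Wol87]{Wol87} S. Wolpert. Geodesic length functions and the Nielsen problem. \emph{J. Differential Geom.} 25 (1987).

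\bibitem[YZ26]{YZ26} Z. Yao and J. Zhang. Non-Hitchin Borel Anosov representations from surface groups to $\mathrm{SL}_{3k}\R$. arXiv:2609.12809.

\end{thebibliography}

\end{document}
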